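\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\KK{\mathbb K}
\newcommand\TT{\mathbb T}
\newcommand\bT{\mathbf T}
\newcommand\one{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\sG{\mathsf G}
\newcommand\sL{\mathsf L}
\newcommand\sN{\mathsf N}
\newcommand\sP{\mathsf P}
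\newcommand\sU{\mathsf U}
\newcommand\sV{\mathsf V}
\newcommand\sW{\mathsf W}
\newcommand\sv{\mathsf v}
\newcommand\sfp{\mathsf p}
\newcommand\fm{\mathfrak m}
\newcommand\DT{\mathrm{DT}}
\newcommand\PT{\mathrm{PT}}
\newcommand\vir{\mathrm{vir}}
\newcommand\pt{\mathrm{pt}}
\newcommand\Leg{\mathrm{Leg}}
\newcommand\hf{\frac12}
\newcommand\ol{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title[Descendent DT/PT for toric Calabi-Yau 4-folds]{Descendent $K$-theoretic DT/PT correspondence\\ for toric Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

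\begin{document}

\begin{abstract}
Cao-Kool-Monavari conjectured a $K$-theoretic DT/PT correspondence for toric Calabi-Yau 4-folds with one particular insertion, the Nekrasov genus. We prove a correspondence with arbitrary descendent insertions. It holds for curves and for surfaces, with no hypothesis on the fixed loci. It is given by an explicit operator, which is built from solid partitions and does not depend on the curve or surface class.

We also show that the Nekrasov genus is, up to scaling and limits, the only rational multiplicative insertion for which the correspondence is a product formula. We find a second, non-multiplicative, product formula, and we show that for at most two legs the descendent correspondence determines all signs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cao-Kool-Monavari \cite{CKM} predicted that Hilbert schemes and moduli spaces of stable pairs on a toric Calabi-Yau 4-fold have the same $K$-theoretic invariants, up to the contribution of points, provided one uses an insertion due to Nekrasov \cite{Nek}. They observed that several other natural insertions do not have this property. In this paper, we determine the relation between the two theories for all descendent insertions.

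Let $X$ be a toric Calabi-Yau 4-fold in the sense of \cite{CKM}, with dense torus $\bT$. Let $\kappa$ be the weight of the volume form and $T=\ker\kappa$. For $v\in H^{\geqslant4}_c(X,\Q)$, there are two moduli spaces:
\begin{itemize}
\item $I_v$ is the Hilbert scheme of proper subschemes $Z\subseteq X$ with $\ch(\O_Z)=v$.
\item $P_v$ parametrizes pairs $(F,s)$, where $F$ is a sheaf with proper support, $\ch(F)=v$, and no non-zero 0-dimensional subsheaf, and $s\in H^0(F)$ has 0-dimensional cokernel.
\end{itemize}
For curve classes, $P_v$ is the moduli space of stable pairs \cite{PT}. For surface classes, it is the moduli space of $\PT_0$ pairs of Bae-Kool-Park \cite{BKP}.

\subsection{Descendent invariants}

Fix a field $\KK\supseteq\Q(t_1^{\hf},t_2^{\hf},t_3^{\hf})$, where $t_1,t_2,t_3$ is a basis of characters of $T$. We write $\ol E$ for the dual of a $K$-theory class $E$, and $\psi^m$ for the Adams operations, with $\psi^{-m}E=\psi^m\ol E$. As in \cite{Nek}, we put
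$$
[E]:=\Lambda_{-1}(\ol E)\otimes\det(E)^{\hf}.
$$
Thus $[x]=x^{\hf}-x^{-\hf}$ for a monomial, $[E+E']=[E][E']$, and $[\ol E]=(-1)^{\rk E}[E]$.

Let $\mathbb F$ be the universal sheaf ($\O_Z$ or $F$). For $\gamma\in K_T(X)$, let $\gamma^{[v]}$ be the derived push-forward of $\gamma\otimes\mathbb F$ to the moduli space. We introduce symbols $p_m(\gamma)$, for $m\in\Z\setminus\{0\}$, and $\delta(\gamma)$, which stand for the classes
$$
p_m(\gamma)=\psi^m(\gamma^{[v]}),\qquad \delta(\gamma)=\det(\gamma^{[v]})^{\hf}.
$$
The space of \emph{descendents} $\cD_X$ is the free module over the polynomial ring $\KK[p_m(\gamma)]$ on the symbols $\delta(\gamma)$ with $\rk\gamma$ odd. This square root is already present in the Nekrasov genus of a line bundle $L$. Up to a power of $y$, its insertion is $\delta(-L)\exp(-\sum_{m>0}p_m(L)y^{-m}/m)$.

We define invariants by the localization formula of Oh-Thomas \cite[Thm.~7.3]{OT}:
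\begin{equation}\label{defglobal}
I_v(\tau):=\sum_{Y\subseteq I_v^T}\chi\Big(Y,\frac{\widehat\O^{\vir}_Y\otimes\tau}{\sqrt{\mathfrak e}_T(N^{\vir})}\Big)\in\KK,\qquad\tau\in\cD_X,
\end{equation}
and similarly $P_v(\tau)$. The sum runs over connected components. Each term depends, through a sign, on an orientation over $Y$. We do not impose \cite[Assumption 1.1]{CKM}, so the components of $P_v^T$ may be singular and of positive dimension.

\subsection{Descendent DT/PT correspondence}

Let $U_\alpha\cong\C^4$ be a toric chart whose coordinates have weights $t_1,\dots,t_4$, so $\kappa=t_1t_2t_3t_4$. Let $\O_\alpha$ be the skyscraper sheaf at its origin, and let $\gamma_\alpha$ be the restriction of $\gamma$ to the origin. Put
$$
\sP_{123}:=(1-t_1)(1-t_2)(1-t_3),\qquad\sP:=\sP_{123}\,(1-t_4).
$$
To a finite non-empty solid partition $\pi\subset\Z^4_{\geqslant0}$ we attach $Z_\pi:=\sum_{w\in\pi}t^w$, the number $\mu_\pi:=\#\{(a,a,a,d)\in\pi: a<d\}$ of \cite{NP,KR}, and the weight
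$$
\omega_\pi:=(-1)^{|\pi|+\mu_\pi}\,\big[\,\ol\sP_{123}Z_\pi\ol Z_\pi-1\,\big]\in\KK.
$$
The character is restricted to $T$ before the bracket is taken. We will see that $\omega_\pi$ is well-defined, and that it vanishes exactly when $(1,1,1,1)\in\pi$.

For a sum $K'$ of $k$ monomials, let $\tau(+_\alpha K')$ be the result of substituting
$$
p_m(\gamma)\mapsto p_m(\gamma)+\psi^m(\gamma_\alpha K'),\qquad\delta(\gamma)\mapsto\delta(\gamma)\det(\gamma_\alpha K')^{\hf}
$$
in $\tau$. Define
\begin{align*}
\Gamma^\infty_\alpha(K')&:=\det(K')^{-\hf}\exp\sum_{m>0}\frac1m\big(1-p_m(\O_\alpha)\big)\psi^{-m}(K'),\\
\Gamma^0_\alpha(K')&:=(-1)^k\det(K')^{\hf}\exp\sum_{m>0}\frac1m\big(1-p_{-m}(\O_\alpha)\big)\psi^{m}(K').
\end{align*}
We define operators on $\cD_X$ by $\sW_0:=1$ and
\begin{align}
\sL_k\tau&:=\sum_\alpha\sum_{|\pi|=k}\omega_\pi\operatorname{Coeff}_{u^0}\Big(\big(\Gamma^\infty_\alpha-\Gamma^0_\alpha\big)(uZ_\pi)\cdot\tau(+_\alpha uZ_\pi)\Big),\label{Lglobal}\\
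\sW_n&:=\sum_{\substack{k_1+\dots+k_r=n\\ k_i\geqslant1}}\frac{\sL_{k_1}\sL_{k_2}\cdots\sL_{k_r}}{k_1(k_1+k_2)\cdots(k_1+\dots+k_r)}.\label{W}
\end{align}
Here $\omega_\pi$ and $Z_\pi$ are evaluated at the weights of $U_\alpha$. Only finitely many terms contribute to the coefficient of $u^0$. Our main result is the following.

\begin{theorem}\label{thmglobal}
Let $X$ be any toric Calabi-Yau 4-fold. There exist orientations over the components of the fixed loci such that, for all $v\in H_c^{\geqslant4}(X,\Q)$ and all $\tau\in\cD_X$,
$$
I_v(\tau)=\sum_{n\geqslant0}P_{v-n\cdot\pt}(\sW_n\tau).
$$
\end{theorem}

\subsection{Vertex correspondence}

Let $C\subset\C^4$ be a monomial subscheme of dimension $\leqslant2$, possibly empty, without isolated or embedded closed points. For example, $C$ can be the Cohen-Macaulay curve with any four legs. Let $Z_C$ be the character of $\O_C$. For $K=z_1+\dots+z_n$, put
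$$
\sG(K):=1-\sP\,(Z_C+K),\qquad\sG_0:=\sG(0),\qquad\cD_n:=(z_1\cdots z_n)^{\hf}\,\KK[z_1^{\pm1},\dots,z_n^{\pm1}]^{S_n}.
$$
In Definition \ref{defvertex} we introduce the \emph{descendent vertices}
$$
\sV^{\DT}_{C,n},\ \sV^{\PT}_{C,n}:\cD_n\to\KK.
$$
They count the ways of adding $n$ boxes to $C$, where $K$ is the character of the added boxes. The local form of \eqref{Lglobal} is the map $\sL_k:\cD_{n+k}\to\cD_n$ given by
\begin{equation}\label{Llocal}
\sL_k:=\sL_k^\infty-\sL_k^0,\qquad(\sL_k^\bullet\tau)(K):=\sum_{|\pi|=k}\omega_\pi\CT_{u=\bullet}\Big(\big[-\ol{\sG(K)}\,uZ_\pi\big]\,\tau(K+uZ_\pi)\Big).
\end{equation}
Here $\CT_{u=\bullet}$ is the constant term of the Laurent expansion at $\bullet\in\{0,\infty\}$. We define $\sW_k$ by \eqref{W}.

\begin{theorem}\label{thmvertex}
For every such $C$, every $n\geqslant0$, and every $\tau\in\cD_n$,
$$
\sV^{\DT}_{C,n}(\tau)=\sum_{k=0}^n\sV^{\PT}_{C,n-k}(\sW_k\tau).
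$$
\end{theorem}

\subsection{Applications: product formulae and signs}

For an insertion $\tau$ defined for all $n$, write $\sV_C(\tau):=\sum_n\sV_{C,n}(\tau)\,q^n$. Nekrasov's insertion is $\sN:=[y\ol K]$, where we adjoin $y^{\hf}$ to $\KK$. Let $\mathsf S_d$ be the finite-dimensional $\KK$-vector space of symmetric functions of degree $d$. Its elements are evaluated on characters as $\lambda$-ring operations.

\begin{corollary}\label{corproduct}
For each $d\geqslant0$ there is an explicit $\mathsf M_d\in\End(\mathsf S_d)[\![q]\!]$, independent of $C$, such that
$$
\sV_C^{\DT}\big(\sN\cdot\varphi(\sG-y)\big)=\sV_C^{\PT}\big(\sN\cdot(\mathsf M_d\varphi)(\sG-y)\big)\qquad\text{for all }\varphi\in\mathsf S_d.
$$
For $d=0$ and $d=1$, this gives the product formulae
\begin{align}
\sV_C^{\DT}(\sN)&=\sV_C^{\PT}(\sN)\ \sV_\varnothing^{\DT}(\sN),\label{d0}\\
(1-y)\,\sV_C^{\DT}\big(\sN\cdot(\sG-y)\big)&=\sV_C^{\PT}\big(\sN\cdot(\sG-y)\big)\ \sV_\varnothing^{\DT}\big(\sN\cdot(\sG-y)\big).\label{d1}
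\end{align}
\end{corollary}

By Remark \ref{compare}, the case $d=0$ contains the existence statements of \cite[Conj.~1.6]{CKM} and \cite[Conj.~6.17]{BKP}.

Cao-Kool-Monavari expected Nekrasov's insertion to be special \cite[Rem.~2.19]{CKM}. Among multiplicative insertions this is true, whatever signs one uses.

\begin{theorem}\label{thmspecial}
Let $0\neq g\in\KK(z^{\hf})$ be regular at all characters of $T$, and let $\tau=\prod_ig(z_i)$. The following are equivalent:
\begin{enumerate}
\item $\sV_C^{\DT}(\tau)=\sV_C^{\PT}(\tau)\,\sV^{\DT}_\varnothing(\tau)$ for all curves $C$ with at most two legs.
\item For every curve $C=Z(x_2^l,x_3^m,x_4^n)$, this identity holds modulo $q^2$ after some change of the signs of the fixed points.
\item $g=g_+z^{\hf}+g_-z^{-\hf}$ for some $g_\pm\in\KK$.
\end{enumerate}
\end{theorem}

In particular, the line bundle in the Nekrasov genus cannot be replaced by any other equivariant $K$-theory class on $\C^4$.

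\begin{proposition}\label{propsigns}
Let $C$ be a curve with at most two legs. Suppose that Theorem \ref{thmvertex} remains true for all $n\leqslant n_0$ and all $\tau$ after changing the signs of some DT and PT fixed points with $n\leqslant n_0$. Then either none or all of these signs were changed.
\end{proposition}

Two questions are not settled here. As in \cite{CKM}, signs are chosen on the fixed loci, and we do not show that they come from a global orientation. Also, \cite[Conj.~1.6]{CKM} predicts that the single identity \eqref{d0} already determines the signs. We do not prove this, and Proposition \ref{propsigns} is a weaker statement.

\subsection{Relations with other works}

For 3-folds, Kuhn-Liu-Thimm proved the $K$-theoretic vertex correspondence \cite{KLT1} and gave an explicit descendent correspondence in the Calabi-Yau limit \cite{KLT2}. For 4-folds, Kool-Rennemo \cite{KR} proved Nekrasov's formula for $\sV^{\DT}_\varnothing(\sN)$. Our quiver model extends theirs, and our use of 2-periodic complexes follows their use of spin modules. Liu \cite{Liu} described the PT fixed loci for any number of legs and conjectured a formula for their contributions. The idea of using the residual torus $\bT/T$ to control signs appears there.

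Bojko-Kuhn-Liu-Thimm \cite{BKLT} proved a general wall-crossing formula for Calabi-Yau 4 categories, in terms of Lie brackets of semistable invariants, and announced applications to curve and surface counting. We do not use their theorem. Our wall-crossing comes from non-abelian localization \cite{Tel,TW,HL}, a method which Karpov-Moreira \cite{KM} developed for $K$-theoretic wall-crossing. We recover the wall-crossing term from Hilbert schemes of points, as Bojko did for projective 4-folds \cite{Boj}. Kimura-Noshita \cite{KN2} describe the DT and PT vertices as two Jeffrey-Kirwan residues of one integrand. The sum in \eqref{Llocal} is, in essence, the derivative at $y=1$ of their D8 $qq$-character \cite{KN1}.

\section{Descendent vertex formalism}

\subsection{Fixed loci}

Let $R=\C[x_1,\dots,x_4]$ with its $\Z^4$-grading, let $\fm$ be the ideal of the origin, and let $\one=(1,1,1,1)$. The $T$-fixed part of a graded module is the sum of its pieces of degree $k\one$, for $k\in\Z$.

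Let $I$ be the ideal of $C$. By assumption $H^0_\fm(I)=H^1_\fm(I)=0$, so $I$ has a graded free resolution
$$
0\to F_2\otimes R\to F_1\otimes R\to F_0\otimes R\to I\to0,\qquad\sG_0=F_0-F_1+F_2.
$$
Since $C$ has codimension $\geqslant2$, the class $\sG(K)$ has rank 1 and trivial determinant. Put $H:=H^2_\fm(I)=H^1_\fm(\O_C)$. By local duality, its graded dual is $H^\vee=\Ext^2_R(I,R)\otimes\kappa$. Define
$$
Y^{\DT}_{C,n}:=\Quot(I,n)^T,\qquad Y^{\PT}_{C,n}:=\Quot(H^\vee,n)^T.
$$
These schemes are projective, because $T$-fixed quotients of finite length are supported at the origin. They parametrize $T$-invariant quotients $I\twoheadrightarrow V$, respectively submodules $V\subseteq H$, of length $n$. In both cases $\cK$ denotes the $\bT$-equivariant bundle with fibre $V$.

\begin{lemma}\label{lemmonomial}
Let $J\neq0$ be a monomial ideal in $R=\C[x_1,\dots,x_d]$, and let $\one=(1,\dots,1)$. Then $\RHom(J,J)_{k\one}$ is $\C$ in cohomological degree 0 for $k\geqslant0$, and is zero for $k<0$. If $J$ has codimension $\geqslant2$, then $\Hom(J,R/J)_{k\one}=0$ for all $k$.
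\end{lemma}

\begin{proof}
Take a finite graded free resolution $F_\bullet$ of $J$ whose generators have degrees $w$ with $x^w\in J$, for example the Taylor resolution. Let $J'$ be the localization of $J$ at any subset of the variables, and let $R'$ be the ring of Laurent polynomials. For $k\geqslant0$ we have $J'_{w+k\one}=R'_{w+k\one}$. Hence
$$
\Hom(F_\bullet,J')_{k\one}=\Hom(F_\bullet,R')_{k\one}\simeq\C.
$$
Taking $J'=J$ proves the first claim for $k\geqslant0$. The same equality shows that the \v Cech complex of $M:=\RHom(J,J)$ is acyclic in these degrees, that is, $(\mathbf R\Gamma_\fm M)_{k\one}=0$ for $k\geqslant0$. Since $M$ is self-dual, local duality gives
\begin{equation}\label{localduality}
(\mathbf R\Gamma_\fm M)_{k\one}^{\,*}\cong M_{-(k+1)\one}[d]\qquad(k\in\Z).
\end{equation}
This proves the first claim for $k<0$. In codimension $\geqslant2$ we have $\Hom(J,J)=\Hom(J,R)$, so $\Hom(J,R/J)\subseteq\Ext^1(J,J)$.
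\end{proof}

Suppose that $C$ is a curve with at most two legs, say along the $x_1$- and $x_2$-axes. Let $\Leg_a\subset\Z^4$ be the corresponding cylinders, infinite in both directions. By \cite[Sect.~2.1]{CKM}, $H$ has one basis vector for each element of
$$
\Sigma:=(\Leg_1\cap\Leg_2)\ \cup\ \{w\in\Leg_1:w_1<0\}\ \cup\ \{w\in\Leg_2:w_2<0\}.
$$
The map $x_a:H_w\to H_{w+e_a}$ is non-zero whenever $w,w+e_a\in\Sigma$. The set $\Sigma$ is convex: if $w\leqslant w'\leqslant w''$ and $w,w''\in\Sigma$, then $w'\in\Sigma$.

\begin{lemma}\label{lemfixed}
\begin{enumerate}
\item $\Hom_R(I,H)^T=0$.
\item $Y^{\DT}_{C,n}$ consists of finitely many reduced points, all monomial.
\item The same holds for $Y^{\PT}_{C,n}$ if $C$ is a curve with at most two legs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Hom(I,H)=H^2(\mathbf R\Gamma_\fm\RHom(I,I))$. By Lemma \ref{lemmonomial} and \eqref{localduality}, the $T$-fixed part of this complex is concentrated in cohomological degree 4.

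Parts (2) and (3) are local forms of results in \cite{CK,BKP}. We include the short arguments. Each $T$-weight space of $I$, or of $H$ in case (3), is a cyclic module over $\C[x_1x_2x_3x_4]$. Since $x_1x_2x_3x_4$ acts nilpotently on $V$, every fixed point is monomial. The tangent space at $I'\subset I$ lies in $\Hom(I',R/I')^T$, which is zero by Lemma \ref{lemmonomial}.

In case (3), let $V$ be spanned by $B\subset\Sigma$, and let $0\neq\phi:V\to H/V$ have degree $k\one$. As $B$ is closed upwards in $\Sigma$, we have $k<0$. Choose $b\in B$ with $\phi(b)\neq0$ and $b_1-b_2$ maximal. All terms of
$$
b+k\one\leqslant b+k\one+e_1\leqslant b-e_2\leqslant b
$$
lie in $\Sigma$. If $b-e_2\in B$, then $\phi(b-e_2)\neq0$. Otherwise $b+k\one+e_1\notin B$, so $x_1\phi(b)\neq0$ and $\phi(b+e_1)\neq0$. Both cases contradict maximality.
\end{proof}

\subsection{Descendent 4-fold vertex}

Put
$$
\sv(K):=\ol\sG_0K-\ol\sP_{123}K\ol K.
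$$
Using $\ol\sP_{123}+\kappa^{-1}\sP_{123}=\ol\sP=\kappa^{-1}\sP$, we find the following identity of $\bT$-characters:
\begin{equation}\label{half}
\sv+\kappa^{-1}\ol\sv=\ol\sG_0K+\kappa^{-1}\sG_0\ol K-\ol\sP K\ol K=\chi(I,I)-\chi(I-K,I-K).
\end{equation}
So $\sv$ is a square root of the change in the virtual tangent space caused by the added boxes.

To treat non-isolated fixed loci, we use a specialization of Thomas's $K$-theoretic Fulton class \cite{Tho}. Split $\bT=T\times\C^*$, and pass to a finite cover whenever roots of characters are needed. Let $Y$ be a projective $\bT$-scheme on which $T$ acts trivially. Write its intrinsic normal cone $\C^*$-equivariantly as $[\cC/B]$, where $\cC$ is a cone and $B$ is a vector bundle. For example, if $Y\subseteq A$ with $A$ smooth, one can take $\cC=C_{Y/A}$ and $B=T_A|_Y$.

Let $\cC'$ and $B'$ be obtained by composing the action with fibrewise scaling by $\kappa^{\hf}$. All fibre weights over $Y^{\bT}$ are then non-integral, so the fixed locus of $\cC'$ is $Y^{\bT}$. By the localization theorem \cite{Ths}, the class of $\O_{\cC'}$ is the push-forward of a unique localized class $\sigma$ on $Y$. Define
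$$
\Phi_Y:=\Lambda_{-1}(\ol{B'})\cdot\sigma\ \in K_0^{\bT}(Y)_{\mathrm{loc}}.
$$
This does not depend on the presentation. Indeed, the fibre product of two presentations is a presentation with bundle $B_1\oplus B_2$. It is a $B_2$-torsor over $\cC_1$, so its class $\sigma$ is $\sigma_1/\Lambda_{-1}(\ol{B_2'})$. Moreover $\Phi_{Y_1\times Y_2}=\Phi_{Y_1}\boxtimes\Phi_{Y_2}$, and $\Phi_Y=1$ for a reduced point.

\begin{definition}\label{defvertex}
For $Y=Y^{\DT}_{C,n}$ or $Y^{\PT}_{C,n}$, and $\tau\in\cD_n$, the descendent vertex is
$$
\sV_{C,n}(\tau):=(-1)^n\,\chi\Big(Y,\Phi_Y\otimes\big[-\kappa^{\hf}\sv(\cK)\big]\otimes\tau(\cK)\Big)\Big|_{\kappa=1},
$$
where $\chi$ is computed by $\bT$-localization.
\end{definition}

Proposition \ref{proploc} shows that there is no pole at $\kappa=1$. Proposition \ref{propglue} shows that this is the Oh-Thomas contribution. Both proofs use $\C^*$-equivariant $K$-theory completed at $\kappa=1$. By this we mean the limit over $N$ of the groups $K_0\big((Y\times(\C^N\setminus0))/\C^*\big)\otimes\KK$. In this theory line bundles have square roots, brackets of $T$-moving bundles are invertible, and the operations of \cite{OT} are defined. Euler characteristics lie in $\KK[\![\kappa-1]\!]$, and their constant terms are obtained by forgetting the $\C^*$-action.

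\begin{lemma}\label{lemtwist}
Let $e$ be a $\KK[\![\kappa-1]\!]$-linear map from the completed $K$-theory of $\cC'$ to that of $Y$. Suppose that, on classes pushed forward from $Y^{\bT}$, it is multiplication by a class $e_0$ on $Y^{\bT}$. Let $\xi$ be a product of equivariant bundles, square roots of line bundles, and inverse brackets of $T$-moving bundles. Then, after expansion at $\kappa=1$,
$$
\chi\big(Y,\Phi_Y\cdot e_0\cdot[-B']\cdot\xi\big)=\chi\big(Y,e(\O_{\cC'})\cdot\det(B')^{-\hf}\cdot\xi\big)\in\KK[\![\kappa-1]\!].
$$
\end{lemma}

\begin{proof}
For some non-zero Laurent polynomial $f$ in $\kappa^{\hf}$, the class $f\cdot\O_{\cC'}$ is pushed forward from a class on $Y^{\bT}$ representing $f\sigma$. Apply $e$, take Euler characteristics, and cancel $f$.
\end{proof}

\subsection{Quiver model}

We first recall a standard operation, see \cite{Chi,OS}. Let $\Lambda$ be a vector bundle on a scheme $W$, and let $s=(a,b)$ be a section of $\Lambda\oplus\Lambda^*$ with $q(s):=b(a)=0$. The exterior algebra of $\Lambda^*$ with differential $\iota_a+b\wedge$ is a 2-periodic complex $\mathcal S$. The components of $s$ act null-homotopically on it. Therefore
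$$
h(\mathcal F):=H^{\mathrm{even}}(\mathcal S\otimes\mathcal F)-H^{\mathrm{odd}}(\mathcal S\otimes\mathcal F)
$$
defines a map $h:K_0(W)\to K_0(Z(s))$, also equivariantly. It has the following properties.
\begin{itemize}
\item It commutes with external products and with push-forward along closed embeddings.
\item It commutes with Gysin pull-back along embeddings of smooth varieties. To see this, tensor with a finite locally free resolution and compare the two spectral sequences.
\item If $\Lambda'$ is a direct summand of $\Lambda$, and the components of $s$ in $\Lambda'\oplus\Lambda'^*$ vanish, then $\Lambda'$ contributes the factor $\Lambda_{-1}(\ol{\Lambda'})$.
\end{itemize}

Let $V=\C^n$ and $G=\GL(V)$. Consider the $G\times\bT$-representation
$$
\cA_n:=\bigoplus_{a=1}^4t_a^{-1}\End(V)\ \oplus\ \Hom(F_0,V)\ \oplus\ \kappa^{-1}\Hom(F_2,V)^*\ \ni\ (B_1,\dots,B_4,i,j).
$$
Substituting $B_a$ for $x_a$ in the resolution of $I$, with any fixed ordering of the variables, gives maps
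$$
\Hom(F_0,V)\xrightarrow{\partial_1}\Hom(F_1,V)\xrightarrow{\partial_2}\Hom(F_2,V).
$$
Let $\Lambda_1:=\bigoplus_{a<b\leqslant3}(t_at_b)^{-1}\End(V)$ and $\Lambda_2:=\Hom(F_1,V)$. We have invariant sections $s_l$ of $\Lambda_l\oplus\kappa^{-1}\Lambda_l^*$, namely
\begin{align*}
s_1&:=\big([B_1,B_2],[B_2,B_3],[B_3,B_1]\,;\,[B_3,B_4],[B_1,B_4],[B_2,B_4]\big),\\
s_2&:=(\partial_1i\,;\,j\partial_2).
\end{align*}
By the Jacobi identity, $q(s_1)=0$. The function $q(s_2)=j\partial_2\partial_1i$ vanishes on the scheme $Z(s_1)$. So we can apply the two operations one after the other, and we obtain
$$
h_2h_1(\O_{\cA_n})\in K_0^{G\times T}(\cM_n),\qquad\cM_n:=Z(s_1,s_2).
$$
A point of $\cM_n$ is an $R$-module structure on $V$, together with module maps $I\to V$ and $H^\vee\to V^*$. When $V$ is supported at the origin, the latter is a map $j:V\to H$.

Put $\sfp:=\sum_{a\leqslant4}t_a^{-1}-1-\sum_{a<b\leqslant3}(t_at_b)^{-1}$ and
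$$
\sv':=\cA_n-\End(V)-\Lambda_1-\Lambda_2=(\ol F_0-\ol F_1)V+\kappa^{-1}F_2\ol V+\sfp V\ol V.
$$
Then $\sv-\sv'=D-\kappa^{-1}\ol D$, where $D=\ol F_2V+(t_1t_2t_3)^{-1}V\ol V$. Writing $r:=\dim F_2$, we get
\begin{equation}\label{flip}
(-1)^{nr}\big[-\kappa^{\hf}\sv'\big]=(-1)^n\big[-\kappa^{\hf}\sv\big].
\end{equation}
Define
$$
\widehat\O_n:=(-1)^{nr}\,h_2h_1(\O_{\cA_n})\otimes\det(\sv')^{-\hf}.
$$
Up to a character of $T$, we have $\det\sv'=(\det V)^{1-2r}$. Hence, for $\tau\in\cD_n$, the product $\widehat\O_n\otimes\tau(V)$ involves no square root of $\det V$. It is a $\KK$-linear combination of equivariant coherent sheaves.

\begin{lemma}\label{lemproper}
The affine quotient $\cM_n/\!\!/G$ has a single $T$-fixed point.
\end{lemma}

\begin{proof}
The invariants are generated by the traces of words $w(B)$ and by the entries of the maps $j\,w(B)\,i:F_0\to F_2$ \cite{LP}. At a $T$-fixed point the support cycle of $V$ is $T$-fixed. So $V$ is supported at the origin, and the traces of non-empty words vanish. The other generators are the matrix entries of the composite $I\to V\to H$. This composite is $T$-fixed, so it is zero by Lemma \ref{lemfixed}(1).
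\end{proof}

Consequently, we can take $G$-invariant sections of a class on $\cM_n$, and then take the Euler characteristic on $\cM_n/\!\!/G$ by $T$-localization. We denote the result by $\chi(\cA_n,-)^G\in\KK$.

\subsection{Localization}

Let $\cA_n^+\subset\cA_n$ be the open set where the image of $i$ generates $V$ under the $B_a$. Let $\cA_n^-$ be the open set where the kernel of $j:V\to F_2$ contains no non-zero invariant subspace. The group $G$ acts freely on both. The quotients $\cA_n^\pm/G$ are smooth, and they are projective over $\cA_n/\!\!/G$.

\begin{proposition}\label{proploc}
The contribution of each connected component to Definition \ref{defvertex} is regular at $\kappa=1$, and
$$
\chi(\cA_n^+/G,\widehat\O_n\otimes\tau)=\sV^{\DT}_{C,n}(\tau),\qquad\chi(\cA_n^-/G,\widehat\O_n\otimes\tau)=\sV^{\PT}_{C,n}(\tau).
$$
Suppose that a component is a reduced point with character $K$, and let $\sv_k$ be the coefficient of $\kappa^k$ in $\sv(K)$. Then $\sum_k\sv_k\leqslant0$, and the point contributes
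\begin{equation}\label{isolated}
(-1)^{n+\sum_{k<0}\sv_k}\ \big[-\sv(K)|_T\big]\ \tau(K).
\end{equation}
\end{proposition}

\begin{proof}
Let $A$ be the $T$-fixed locus of $\cA_n^\pm/G$, which is smooth. Let $Y\subseteq A$ be the zero scheme of $(s_1,s_2)$. On $A$, the sections $i,j,s_1,s_2$ take values in the $T$-fixed parts of their bundles.

In the case $-$, the kernel of $\partial_1$ on $\Hom(F_0,V)^T$ at a point of $Y$ is $\Hom_R(I,V)^T\subseteq\Hom_R(I,H)^T=0$. Hence $i$ vanishes on the scheme $Y$, and $Y=Y^{\PT}_{C,n}$. In the case $+$, the $T$-fixed kernel of the transpose of $\partial_2$ is $\Hom_R(V,H)^T\subseteq\Hom_R(I,H)^T=0$. Hence $j$ vanishes on $Y$, and $Y=Y^{\DT}_{C,n}$. In both cases
\begin{equation}\label{qs2}
q(s_2)\in\mathcal I_{Z(s_1)}\cdot\mathcal I_Y\subseteq\O_A.
\end{equation}
By localization on $\cA_n^\pm/G$ and the properties of $h$,
\begin{equation}\label{Tloc}
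\chi(\cA_n^\pm/G,\widehat\O_n\otimes\tau)=(-1)^{nr}\chi\Big(Y,h_2^fh_1^f(\O_A)\cdot\det(\sv'^f)^{-\hf}\cdot[-\sv'^{\,\mathrm{mov}}]\cdot\tau\Big).
\end{equation}
Here $f$ and $\mathrm{mov}$ denote $T$-fixed and $T$-moving parts, and $\sv'^f=T_A-\Lambda_1^f-\Lambda_2^f$.

Consider the deformation of $A$ to $\cC=C_{Y/A}$, with parameter $\eta$. The sections $s_1/\eta$ and $s_2/\eta$ are regular on the total space, and their common zero scheme is $Y\times\C$. We have $q(s_1/\eta)=0$. By \eqref{qs2}, $q(s_2/\eta)$ vanishes on $Z(s_1/\eta)$. So both operations are defined on the total space, and they produce a class on $Y\times\C$. Restricting it to $\eta=1$ and $\eta=0$ gives
$$
h_2^fh_1^f(\O_A)=h_2^fh_1^f(\O_\cC).
$$
On $\cC$ the sections are homogeneous of degree 1. On $\cC'$ they are therefore invariant sections of $\Lambda_l'\oplus\Lambda_l'^*$, where $\Lambda_l':=\kappa^{\hf}\Lambda_l^f$. Thus the operations on $\cC'$ are $\bT$-equivariant. Apply Lemma \ref{lemtwist} with
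$$
e=\det(\Lambda_1'+\Lambda_2')^{\hf}\,h_2^fh_1^f,\qquad e_0=[\Lambda_1'+\Lambda_2'].
$$
It shows, component by component, that \eqref{Tloc} equals $(-1)^{nr}\chi(Y,\Phi_Y[-\kappa^{\hf}\sv']\tau)|_{\kappa=1}$. The first statement now follows from \eqref{flip}.

At a reduced point, $\cC=T_A$ and $(s_1,s_2)$ is an injective linear map on it. The subspaces $L_1=s_1(T_A)$ and $L_2=s_2(\ker s_1)$ are isotropic, and $T_A\cong L_1\oplus L_2$. Hence
$$
\sum_k(\sv_k+\sv_{-1-k})\kappa^k=\sv'^f+\kappa^{-1}\ol{\sv'^f}=-L_1^\perp/L_1-L_2^\perp/L_2.
$$
So either $\sum_k\sv_k<0$, or $\sv_k=-\sv_{-1-k}$ for all $k$. The $T$-fixed part of $\sv$ contributes $\prod_k[\kappa^{k+\hf}]^{-\sv_k}$. In the first case this vanishes at $\kappa=1$, and so does \eqref{isolated}. In the second case it equals $(-1)^{\sum_{k<0}\sv_k}$.
\end{proof}

\begin{remark}\label{compare}
By \eqref{half}, the weight which \cite{CKM} or \cite{BKP} attach to a fixed point is, up to sign, the weight of $C$ times $[-\sv(K)]\,[y\ol K]$. This is because two square roots of the same $T$-character have the same bracket up to sign. Suppose that $Y^{\PT}_{C,n}$ is finite and reduced for all $n$, as in those papers. Then, for one choice of signs, their DT and PT vertices are $\sV^{\DT}_C(\sN)$ and $\sV^{\PT}_C(\sN)$ times a common factor.
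\end{remark}

We need the case $C=\varnothing$ explicitly. It recovers the sign rule of \cite{NP,KR}.

\begin{lemma}\label{lempoints}
The $T$-character $\sv(Z_\pi)=Z_\pi-\ol\sP_{123}Z_\pi\ol Z_\pi$ has no constant term, and
$$
\sV^{\DT}_{\varnothing,n}(\tau)=\sum_{|\pi|=n}(-1)^{n+\mu_\pi}\big[\,\ol\sP_{123}Z_\pi\ol Z_\pi-Z_\pi\big]\,\tau(Z_\pi).
$$
\end{lemma}

\begin{proof}
By \eqref{half} and Lemma \ref{lemmonomial}, we have $\sv_k=-\sv_{-1-k}$. Let $k\geqslant0$. The coefficient of $\kappa^k$ in $\ol\sP_{123}Z_\pi\ol Z_\pi$ is the sum, over $w\in\pi$, of the coefficient of $t^{w+k\one}$ in $\ol\sP_{123}Z_\pi$. We may extend the sum to all $w\geqslant0$, because the added terms vanish. It then telescopes to $\#\{d\geqslant k:(k,k,k,d)\in\pi\}$. Hence $\sum_{k\geqslant0}\sv_k=-\mu_\pi$, and we apply \eqref{isolated}.
\end{proof}

In particular, the constant term of $\ol\sP_{123}Z_\pi\ol Z_\pi-1$ on $T$ is $\#\{k\geqslant1:k\one\in\pi\}$. This proves the claims about $\omega_\pi$ in the introduction.

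\section{Wall-crossing}

In this section all characters are restricted to $T$.

\subsection{Two stratifications}

Dropping $i$ and $j$ from the quiver model gives a functional on symmetric Laurent polynomials in $k$ variables:
$$
\langle g\rangle_k:=\chi\Big(\End(V)^4,\ h_1(\O)\otimes\det(\sfp V\ol V)^{-\hf}\otimes g(V)\Big)^{\GL(V)},\qquad V=\C^k.
$$
It is defined by the argument of Lemma \ref{lemproper}. The centre of $\GL(V)$ acts trivially on $h_1(\O)$, so $\langle g\rangle_k$ only depends on the degree 0 part of $g$. For $\bullet\in\{0,\infty\}$, define $\sU_k^\bullet:\cD_{n+k}\to\cD_n$ by
$$
(\sU_k^\bullet\tau)(K):=\Big\langle\big[-\ol{\sG(K)}K'\big]_\bullet\ \tau(K+K')\Big\rangle_k.
$$
The functional is applied to the $k$ variables of $K'$. The subscript $0$, respectively $\infty$, means expansion in increasing, respectively decreasing, powers of these variables. With $\Exp(E):=\exp\sum_{m>0}\psi^m(E)/m$, the two expansions are
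\begin{equation}\label{expansions}
[-E]_0=(-1)^{\rk E}\det(E)^{\hf}\Exp(E),\qquad[-E]_\infty=\det(E)^{-\hf}\Exp(\ol E),
\end{equation}
for $E$ homogeneous of degree 1 in $K'$.

\begin{proposition}\label{propwc}
For every $\tau\in\cD_n$,
$$
\sum_{k=0}^n\sV^{\DT}_{C,n-k}(\sU^0_k\tau)=\chi(\cA_n,\widehat\O_n\otimes\tau)^G=\sum_{k=0}^n\sV^{\PT}_{C,n-k}(\sU^\infty_k\tau).
$$
\end{proposition}

\begin{proof}
Let $S_k\subset\cA_n$ be the locus where the image of $i$ generates a subspace of codimension $k$. These are the Kempf-Ness strata for the stability condition defining $\cA_n^+$. Write $V=V'\oplus V''$ with $\dim V''=k$. Let $G'=\GL(V')\times\GL(V'')$, and let $G_{V'}$ be the parabolic subgroup preserving $V'$. Let
$$
\iota:Z_k:=\cA^+_{n-k}\times\End(V'')^4\hookrightarrow\cA_n
$$
be the block diagonal locus. Then $S_k=G\times_{G_{V'}}\widetilde Z_k$, where $\widetilde Z_k\to Z_k$ is the vector bundle with fibre $\Hom(V'',V')^4\oplus\Hom(F_2,V'')^*$.

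Split the normal class of $[Z_k/G']\to[\cA_n/G]$ as $\cN=\cN^++\cN^-$, where the centre of $\GL(V'')$ acts on $\cN^\pm$ with weight $\pm1$. Then $\cN^+$ is the normal bundle of $S_k$. The class $\cN^-$ is the fibre of $\widetilde Z_k$ minus the nilradical $\Hom(V'',V')$. For an equivariant class $\beta$ supported on $\cM_n$, the non-abelian localization formula \cite{Tel,TW,HL} states
\begin{equation}\label{nal}
\chi(\cA_n,\beta)^G=\sum_k\chi\Big(Z_k,\ \iota^!\beta\otimes\Sym(\ol{\cN^-})\otimes(-1)^{\rk\cN^+}\det\cN^+\otimes\Sym(\cN^+)\Big)^{G'}.
\end{equation}

We recall why it applies in this non-proper setting. The local cohomology of $\beta$ along $S_k$ is filtered with graded pieces $\beta|_{S_k}\otimes\det\cN^+\otimes\Sym^m\cN^+$, shifted by $\rk\cN^+$. Invariant cohomology on $S_k$ is computed on $Z_k$. The factor $\Sym(\ol{\cN^-})$ comes from the functions on the fibres of $\widetilde Z_k$ and from the Lie algebra cohomology of the nilradical. Both symmetric algebras are generated in positive weight, so only finitely many graded pieces have invariants. Each piece gives coherent sheaves on $\cA_n/\!\!/G$, because $\cA^+_{n-k}/\GL(V')$ is projective over its affine quotient and the direct sum map of affine quotients is finite. These sheaves are supported on $\cM_n/\!\!/G$. Thus \eqref{nal} comes from a finite identity in $K_0^T(\cM_n/\!\!/G)$, and Lemma \ref{lemproper} allows us to apply $\chi$.

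The factor following $\iota^!\beta$ in \eqref{nal} is the expansion of $1/\Lambda_{-1}(\ol\cN)$ in increasing powers of $V''$. On $Z_k$, the sections $s_1$ and $s_2$ are block diagonal, and $s_2$ has no $V''$-component. Write $K,K'$ for the characters of $V',V''$. By the properties of $h$, the class $\iota^!\widehat\O_n/\Lambda_{-1}(\ol\cN)$ is the external product of $\widehat\O_{n-k}$ and the class defining $\langle\,\cdot\,\rangle_k$, multiplied by
$$
(-1)^{kr}\big[-(\ol F_0-\ol F_1)K'-F_2\ol{K'}-\sfp\,(K\ol{K'}+\ol KK')\big]=\big[-\ol{\sG(K)}K'\big].
$$
Here we used $\rk\sfp=0$ and $\sfp+\ol\sfp=-\sP=-\ol\sP$. Taking $\beta=\widehat\O_n\otimes\tau$ and using Proposition \ref{proploc} gives the first equality.

For the second equality, stratify by the dimension $k$ of the largest invariant subspace $V''\subseteq\ker j$. Now $Z_k=\cA^-_{n-k}\times\End(V'')^4$, and the fibre of $\widetilde Z_k$ is $\Hom(V',V'')^4\oplus\Hom(F_0,V'')$. The roles of $\cN^+$ and $\cN^-$ are exchanged. So the same rational function appears, expanded in decreasing powers of $K'$.
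\end{proof}

\subsection{The wall-crossing operator}

The functionals $\langle\,\cdot\,\rangle_k$ are determined by the following recursion.

\begin{proposition}\label{proprec}
For every symmetric Laurent polynomial $g$ in $n\geqslant1$ variables,
$$
n\,\langle g\rangle_n=\sum_{1\leqslant|\pi|\leqslant n}\omega_\pi\operatorname{Coeff}_{u^0}\Big\langle\big[\sP\,\ol{uZ_\pi}\,K'\big]_0\ g(uZ_\pi+K')\Big\rangle_{n-|\pi|}.
$$
\end{proposition}

\begin{proof}
If $g$ is homogeneous of degree $d$, each term $\langle\cdots\rangle$ on the right is a multiple of $u^d$. So we may assume $d=0$ and set $u=1$. Define
$$
\theta(K):=\sum_iz_i^{\hf}\prod_{j\neq i}[z_j]=[K]\sum_i\frac1{1-z_i^{-1}}.
$$
We apply Proposition \ref{propwc} to $C=\varnothing$ and $\tau=g\theta\in\cD_n$.

Since $H=0$, only $k=n$ contributes to the PT side. The expansion of $1/(1-z^{-1})$ at $\infty$ is $1+z^{-1}+\cdots$, so this side equals $n\langle g\rangle_n$. The expansion at $0$ is $-z-z^2-\cdots$, so the term $k=n$ on the DT side vanishes.

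By Lemma \ref{lempoints}, the remaining DT terms are sums over non-empty solid partitions $\pi$. As $Z_\pi$ contains the monomial 1, we have $\theta(Z_\pi+K')=[Z_\pi-1]\,[K']$. Moreover
$$
\big[-\ol{\sG(Z_\pi)}K'\big]=[-K']\,\big[\sP\ol Z_\pi K'\big].
$$
The factors $[K']$ and $[-K']$ cancel. The weight in Lemma \ref{lempoints} times $[Z_\pi-1]$ is $\omega_\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmvertex}]
Apply Proposition \ref{proprec} to each homogeneous part of
$$
g(K'')=\big[-\ol{\sG(K)}K''\big]_\bullet\ \tau(K+K'').
$$
This writes $n\,(\sU^\bullet_n\tau)(K)$ as a sum over $\pi$, with weights $\omega_\pi$, in which we apply $\operatorname{Coeff}_{u^0}$ and $\langle\,\cdot\,\rangle_{n-|\pi|}$ to
$$
\big[-\ol{\sG(K)}\,uZ_\pi\big]_\bullet\ \big[\sP\,\ol{uZ_\pi}\,K'\big]_0\ \big[-\ol{\sG(K)}K'\big]_\bullet\ \tau(K+uZ_\pi+K').
$$
The middle factor is expanded in increasing powers of $K'/u$.

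For $\bullet=0$, the second and third factors combine to $[-\ol{\sG(K+uZ_\pi)}K']_0$. We apply $\langle\,\cdot\,\rangle$ first, and then take the constant term at $u=0$. For $\bullet=\infty$, we use $[\sP\,\ol{uZ_\pi}K']=[\sP\ol{K'}uZ_\pi]$. The first and second factors then combine to the expansion of $[-\ol{\sG(K+K')}\,uZ_\pi]$ at $u=\infty$. We take the constant term first, and then apply $\langle\,\cdot\,\rangle$. This gives
\begin{equation}\label{ode}
n\,\sU^0_n=\sum_{k=1}^n\sL^0_k\,\sU^0_{n-k},\qquad n\,\sU^\infty_n=\sum_{k=1}^n\sU^\infty_{n-k}\,\sL^\infty_k.
\end{equation}

The operators $\sL^0_k$ and $\sL^\infty_l$ commute. Indeed, both products are sums over pairs $\pi,\pi'$ of $\omega_\pi\omega_{\pi'}$ times the constant term of
$$
\big[-\ol{\sG(K)}(uZ_\pi+u'Z_{\pi'})\big]\ \big[\sP\,uZ_\pi\ol{u'Z_{\pi'}}\big]\ \tau(K+uZ_\pi+u'Z_{\pi'}),
$$
expanded as a Laurent series in $u$ and $1/u'$. By \eqref{ode}, $\sL^\infty_l$ then commutes with every $\sU^0_k$.

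Form the series $\sU^\bullet=\sum_k\sU^\bullet_kq^k$ and $\sL^\bullet=\sum_k\sL^\bullet_kq^k$ of operators on $\prod_n\cD_n$. As $\sU^\bullet_0=1$, we can define $\sW:=\sU^\infty(\sU^0)^{-1}$. Proposition \ref{propwc} says that $\sV_C^{\DT}\circ\sU^0=\sV_C^{\PT}\circ\sU^\infty$, so $\sV_C^{\DT}=\sV_C^{\PT}\circ\sW$. By \eqref{ode},
\begin{equation}\label{Wode}
q\frac{d}{dq}\sW=\sU^\infty\sL^\infty(\sU^0)^{-1}-\sU^\infty(\sU^0)^{-1}\sL^0=\sW\cdot\sum_{k\geqslant1}\sL_kq^k.
\end{equation}
Thus the coefficients of $\sW$ satisfy $n\sW_n=\sum_k\sW_{n-k}\sL_k$. The solution with $\sW_0=1$ is \eqref{W}.
\end{proof}

\section{Global correspondence}

Let $C\subset X$ run over the proper $\bT$-invariant subschemes of dimension $\leqslant2$ without isolated or embedded closed points. Write $C_\alpha:=C\cap U_\alpha$. For $\tau\in\cD_X$ and integers $n_\alpha\geqslant0$, the substitution
$$
\gamma^{[v]}=\chi(X,\gamma\otimes\O_C)+\sum_\alpha\gamma_\alpha K_\alpha
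$$
defines an element $\tau_C\in\bigotimes_\alpha\cD_{n_\alpha}$.

\begin{proposition}\label{propglue}
The scheme $P_v^T$ is the disjoint union of the products $\prod_\alpha Y^{\PT}_{C_\alpha,n_\alpha}$ with $\ch(\O_C)+\sum_\alpha n_\alpha\cdot\pt=v$. For suitable orientations, such a product contributes
$$
\mathsf E_C\cdot\Big(\bigotimes_\alpha\sV^{\PT}_{C_\alpha,n_\alpha}\Big)(\tau_C)
$$
to $P_v(\tau)$, where $\mathsf E_C\in\KK$ only depends on $C$. The same holds for $I_v$, with $\DT$ in place of $\PT$ and with the same $\mathsf E_C$.
\end{proposition}

\begin{proof}
\emph{Fixed loci.} The scheme $I_v^T=I_v^{\bT}$ is finite and reduced \cite{CK,BKP}. Together with Lemma \ref{lemfixed}(2), this gives the description of $I_v^T$. It also shows that only finitely many $C$ occur for each $v$.

A $T$-fixed pair is an extension $0\to\O_C\to F\to Q\to0$, with $Q$ supported on $X^T$. In each chart we have $\Ext^1(Q,\O_C)=\Hom(Q,H)$, also in families. The sheaf $F$ has no 0-dimensional subsheaf exactly when $Q\to H$ is injective (compare \cite[Prop.~1.8]{PT}). So the disjoint union maps bijectively to $P_v^T$.

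To see that this map is an isomorphism, take a $T$-equivariant family $(F,s)$ over a local Artin ring. Away from $X^T$, it is a family of $T$-invariant subschemes. This family is constant, by Lemma \ref{lemmonomial} with $d=3$ applied on the open sets $\{x_a\neq0\}\subset U_\alpha$. As $F$ has no sections supported at points, we get $I_C\cdot s=0$. Hence $s$ factors through the constant family $\O_C$. The resulting map is injective on the closed fibre, so its cokernel is flat. The family therefore comes from a unique family in the product of Quot schemes.

\emph{The contribution of a component.} Let $Y$ be a connected component of either fixed locus, and let $\mathbb I$ be the universal ideal sheaf or complex $\{\O\to\mathbb F\}$. Let $\TT=\RHom_X(\mathbb I,\mathbb I)_0[1]$ be the virtual tangent complex on $Y$. By Serre duality, $\TT':=\kappa^{\hf}\TT$ is $\bT$-equivariantly self-dual. Choose an equivariant self-dual resolution $B'\to E'\to B'^*$ of its $T$-fixed part \cite[Prop.~4.1, Sect.~7]{OT}. The obstruction theory presents the intrinsic normal cone of $Y$ as $[\cC/B]$, where $\cC'\subset E'$ is an invariant isotropic cone.

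Given an orientation, the definition in \cite[Sect.~5]{OT} is
$$
\widehat\O^{\vir}_Y=\sqrt{0^*}(\O_\cC)\cdot\det(B)^{-\hf}.
$$
The operation $\sqrt{0^*}$ commutes with push-forward and Gysin pull-back. On classes supported on the zero section, it is multiplication by the square root Euler class. So Lemma \ref{lemtwist} applies with $e=\sqrt{0^*}$ and $e_0=\sqrt{\mathfrak e}(E')$. It shows that the term of $Y$ in \eqref{defglobal} is
\begin{equation}\label{OTterm}
\chi\Big(Y,\frac{\Phi_Y\otimes\tau}{\sqrt{\mathfrak e}_{\bT}(\TT')}\Big)\Big|_{\kappa=1}.
\end{equation}
The denominator is taken on $Y^{\bT}$, where $\TT'$ has no $\bT$-fixed part. There it is $\pm$ the bracket of the positive weight part of $\TT'$. The sign compares the given orientation with the one induced by the weight decomposition \cite[Sect.~7]{OT}. In particular, this class is multiplicative in orthogonal sums and constant in families over the affine line. For a hyperbolic complex $\mathbb E\oplus\mathbb E^\vee[-2]$ with its natural orientation, it is $[\mathbb E]$ up to a sign depending only on the rank.

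\emph{Orientations.} The complex $\mathbb I$ is an extension of $I_C$ and $Q[-1]$, in one order or the other. Here $Q=I_C/I_Z$ in the DT case. Scaling the extension class gives a $\bT$-equivariant family over $Y\times\C$, with special fibre $I_C\oplus Q[-1]$. This deforms $\TT$, through self-dual complexes, to the orthogonal sum of:
\begin{itemize}
\item the constant complex $\RHom(I_C,I_C)_0[1]$,
\item the hyperbolic complex on $\RHom(I_C,Q)$, whose class in the chart $U_\alpha$ is $\ol\sG_0\cK_\alpha$,
\item the complex $\RHom(Q,Q)[1]$ with its Serre pairing.
\end{itemize}
Passing to trace-free parts does not alter the last pairing. The correction is a product of two traces, and it vanishes because $\mathbf R\Gamma_{X^T}(\O_X)$ is concentrated in degree 4.

In each chart, $\RHom(Q,Q)$ is the Koszul complex $\bigwedge^\bullet\C^4\otimes\End(\cK_\alpha)$, paired by wedge product and trace. We scale its differential to zero as well. It then becomes hyperbolic on the sum of its first two terms and $\Lambda_1$, which has class $\sfp\,\cK_\alpha\ol\cK_\alpha$.

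Fix an orientation of $\RHom(I_C,I_C)_0$. The final complex is then oriented over all of $Y$. Orientations extend uniquely along the affine line, so $\TT$ is oriented over $Y$. For this orientation,
$$
\frac1{\sqrt{\mathfrak e}_{\bT}(\TT')}=\pm\frac{\prod_\alpha[-\kappa^{\hf}\sv(\cK_\alpha)]}{\sqrt{\mathfrak e}_{\bT}\big(\kappa^{\hf}\RHom(I_C,I_C)_0[1]\big)},
$$
with one sign on all of $Y^{\bT}$. After reversing the orientation if necessary, this sign is $(-1)^{\sum n_\alpha}$. The reciprocal of the denominator on the right is regular at $\kappa=1$, by \eqref{OTterm} for the point $C$ of the Hilbert scheme with insertion 1. Let $\mathsf E_C$ be its value. Substituting into \eqref{OTterm} and using the multiplicativity of $\Phi_Y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmglobal}]
The map $\tau\mapsto\tau_C$ sends $1-p_m(\O_\alpha)$ to $\psi^m\sG(K_\alpha)$. By \eqref{expansions}, it sends $\Gamma^\bullet_\alpha(K')$ to $[-\ol{\sG(K_\alpha)}K']_\bullet$. It therefore intertwines the operator \eqref{Lglobal} with the sum over $\alpha$ of the local operators \eqref{Llocal}. Local operators for different $\alpha$ act on different tensor factors, so they commute. By \eqref{Wode}, the global series $\sum_n\sW_nq^n$ is then intertwined with the tensor product of the local series. Apply Theorem \ref{thmvertex} in each chart, multiply by $\mathsf E_C$, and sum over $C$ using Proposition \ref{propglue}.
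\end{proof}

\section{Applications}

\subsection{Product formulae}

\begin{proof}[Proof of Corollary \ref{corproduct}]
The class $\widetilde\sG:=\sG(K)-y$ has rank 0 and determinant $y^{-1}$. For $K'=uZ_\pi$ with $|\pi|=k$, we have
$$
\big[-\ol{\sG(K)}K'\big]\,\big[y\ol{K'}\big]=(-1)^k\big[-\ol{\widetilde\sG}K'\big].
$$
By \eqref{expansions}, this is $(-y^{-\hf})^k\Exp(\widetilde\sG\,\ol{K'})$ at $u=\infty$, and $(-y^{\hf})^k(1+O(u))$ at $u=0$. Replacing $K$ by $K+K'$ replaces $\varphi(\widetilde\sG)$ by $\varphi(\widetilde\sG-u\sP Z_\pi)$, which is a polynomial in $u$. Hence $\sL_k(\sN\cdot\varphi(\widetilde\sG))=\sN\cdot(\ell_k\varphi)(\widetilde\sG)$, where
$$
(\ell_k\varphi)(A):=(-1)^k\sum_{|\pi|=k}\omega_\pi\Big(y^{-\frac k2}\operatorname{Coeff}_{u^0}\big(\Exp(A\ol Z_\pi/u)\,\varphi(A-u\sP Z_\pi)\big)-y^{\frac k2}\varphi(A)\Big).
$$
The operator $\ell_k$ preserves $\mathsf S_d$ and does not depend on $C$. Let the coefficient of $q^n$ in $\mathsf M_d$ be \eqref{W}, with $\ell_k$ in place of $\sL_k$. The first claim then follows from Theorem \ref{thmvertex}. For $d=0,1$, the space $\mathsf S_d$ is 1-dimensional, so $\mathsf M_d$ is a scalar. Taking $C=\varnothing$ determines this scalar and gives \eqref{d0} and \eqref{d1}.
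\end{proof}

\subsection{Multiplicative insertions}

\begin{proof}[Proof of Theorem \ref{thmspecial}]
All fixed points involved are isolated and reduced, so \eqref{isolated} defines the vertices for rational $g$.

Assume (3). By \eqref{expansions}, we have $\sL_k\tau=(g_+^k-(-g_-)^k)\big(\sum_{|\pi|=k}\omega_\pi\big)\,\tau$. So $\sW$ acts on $\tau$ by a scalar series independent of $C$, and (1) follows from Theorem \ref{thmvertex}. Clearly (1) implies (2).

Assume (2). Put $a=t_2^l$, $b=t_3^m$, $c=t_4^n$, so that $\sG_0=1-(1-a)(1-b)(1-c)$. The DT fixed points with one box have characters $a,b,c$. The only such PT fixed point has character $abc/\kappa$. Let $r_p:=[1-\ol\sG_0p]$, which is the residue of $[-\ol\sG_0z]\,dz/z$ at $z=p$. Explicitly,
$$
r_a=\frac{[b]\,[c]\,[bc/a]}{[a/b]\,[a/c]\,[bc]},\qquad r_{abc}=\frac{[a]\,[b]\,[c]}{[ab]\,[ac]\,[bc]},
$$
and $r_b,r_c$ are obtained by symmetry. By \eqref{isolated}, the weights of these fixed points are $\pm r_p$ times the weight of the single box for $C=\varnothing$. So (2) says that
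\begin{equation}\label{funceq}
\sum_{p\in\{a,b,c,abc\}}\epsilon_p\,g(p)\,r_p=g(1)
\end{equation}
for some signs $\epsilon_p$. As $l,m,n$ vary, the triples $(a^{\hf},b^{\hf},c^{\hf})$ are Zariski dense over $\KK$. There are finitely many choices of signs. Hence, for one choice, \eqref{funceq} is an identity of rational functions in $a^{\hf},b^{\hf},c^{\hf}$.

By the residue theorem, \eqref{funceq} holds for $g=z^{\pm\hf}$ with all $\epsilon_p=1$. Along $a^{\hf}=b^{\hf}$ only $r_a$ and $r_b$ have poles, so their residues are opposite. For our $g\neq0$, this forces $\epsilon_a=\epsilon_b$. In the same way $\epsilon_a=\epsilon_c$, and the pole along $(bc)^{\hf}=1$ gives $\epsilon_a=\epsilon_{abc}$. Setting $c^{\hf}=1$ gives $\epsilon_cg(1)=g(1)$. So we may take all $\epsilon_p=1$.

After subtracting a linear combination of $z^{\pm\hf}$, we may assume that $g$ vanishes to order at least 2 at $z^{\hf}=1$. Divide \eqref{funceq} by $[c]$ and let $c^{\hf}\to1$. For $\phi(z):=g(z)/[z]$, we obtain
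$$
\phi(ab)=\phi(a)+\phi(b).
$$
Then $z\,d\phi/dz$ is constant. Since $\phi$ is rational in $z^{\hf}$, this constant is zero. Hence $\phi=0$, which proves (3).
\end{proof}

\subsection{Signs}

\begin{proof}[Proof of Proposition \ref{propsigns}]
We use the notation introduced before Lemma \ref{lemfixed}. A DT fixed point is a finite set $K$ of exponents of $I$ which is closed downwards in $I$. A PT fixed point is a finite set $B\subset\Sigma$ which is closed upwards in $\Sigma$. We identify these sets with their characters.

\emph{All weights are non-zero.} We must show that $\sv+\ol\sv$ has no constant term on $T$. On the DT side this follows from \eqref{half} and Lemma \ref{lemmonomial}. On the PT side, write $B=B'\sqcup\{b\}$ with $b$ minimal in $B$. Adding $b$ changes the constant term by $2\nu-2$, where $\nu$ is the sum over $k$ of the coefficients of $t^{b+k\one}$ in $\sG(B')$. For $k\leqslant0$, this monomial occurs neither in $\sG_0$ nor in $\sP B'$. For $k\geqslant1$, we use
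$$
\sG(B')=1+\sP\cdot(\Sigma\setminus B'),
$$
which holds because $Z_C+\Sigma=\Leg_1+\Leg_2$ and $\sP\cdot\Leg_a=0$. Since $b$ is maximal in $\Sigma\setminus B'$, the coefficient is 1 for $k=1$ and 0 for $k\geqslant2$. So $\nu=1$, and the claim follows by induction.

\emph{Distinct fixed points with $n\geqslant1$ have distinct $T$-characters.} On each line $w+\Z\one$, the set $K$ is an initial segment of the exponents of $I$, and $B$ is a final segment of $\Sigma$. This separates two DT points, or two PT points.

Suppose that $K$ and $B$ have the same $T$-character. Choose a $T$-weight in it which minimizes $w_1+w_2-2w_3$, represented by $c\in K$ and $b\in B$. Then $c-e_1,c-e_2\notin K$ and $b+e_3\notin B$. Since $b$ lies in a leg and $c$ does not, we have $c=b+k\one$ with $k\geqslant1$. If $b\in\Leg_1$, then $c_2\geqslant1$, so $c-e_2$ lies in a leg. This leg is not $\Leg_2$, because $c\notin\Leg_2$. As $b+e_3\leqslant c-e_2$, we get $b+e_3\in\Leg_1$. Likewise, $b\in\Leg_2$ implies $b+e_3\in\Leg_2$. Hence $b+e_3\in\Sigma$, so $b+e_3\in B$. This is a contradiction.

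\emph{Conclusion.} For $n=0$, the DT and PT signs must be changed together. After multiplying all signs by $-1$ if necessary, we may assume that they are unchanged. Suppose that some sign is changed, and let $n\geqslant1$ be the smallest number of boxes for which this happens. Subtracting the two identities for this $n$ gives a non-trivial linear relation between the evaluations of $\cD_n$ at distinct unordered $n$-tuples of characters. Such evaluations are linearly independent, so no sign is changed.
\end{proof}

\end{document}
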